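\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\def\G{{\mathcal G}}\def\HH{{\mathcal H}}\def\LL{{\mathcal L}}
\def\ex{{\mathbb E}}\def\pr{{\mathbb P}}\def\eps{\varepsilon}
\def\dd{{\bf d}}\def\rr{{\bf r}}\def\ee{{\bf e}}
\newcommand{\br}[1]{\langle #1\rangle}
\title{Uniform generation of power-law graphs\\ up to the threshold of graphicality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We give an exactly uniform sampler for simple graphs with a given degree sequence. If the degrees have sum $M$ and satisfy the Erd\H os--Gallai inequalities with relative slack $\eps$, its expected running time is $M(\eps^{-1}\log M)^{O(1)}$. The slack may tend to zero, and vertices of linear degree are allowed. This gives nearly linear time for power-law degrees with every exponent $\gamma>1$: for all bounded power laws with $\gamma>2$, for almost all graphical i.i.d.\ sequences at the critical exponent $\gamma=2$, and for $1<\gamma<2$ with a cutoff up to the sharp threshold at which the graphs cease to exist. The sampler is built from a procedure that updates a uniform sample in time $(\eps^{-1}\log M)^{O(1)}$ when two degrees change by one.
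\end{abstract}

\section{Introduction}

Let $\dd=(d_1,\dots,d_n)$ be a graphical sequence with sum $M$ and largest term $\Delta$. We wish to draw a graph exactly uniformly from the set $\G(\dd)$ of simple graphs with these degrees, in little more time than it takes to write the graph down. In network modelling the degrees usually follow a power law, with the number of vertices of degree $k$ roughly proportional to $k^{-\gamma}$. The problem gets harder as $\gamma$ decreases, because the large degrees compete more strongly for neighbours.

Fast exact samplers have mostly followed McKay and Wormald~\cite{MW}. They generate a random multigraph, remove its loops and multiple edges by switchings, and restore uniformity by rejection. Gao and Wormald~\cite{GW} took this method below $\gamma=3$. They call a sequence of positive integers \emph{plib} with parameter $\gamma>1$ if at most $Kni^{1-\gamma}$ of its terms are at least $i$, for all $i$ and a fixed $K$. For $\gamma>2.8811$ they obtained expected time $O(n^{4.081})$. Arman, Gao and Wormald~\cite{AGW}, with a repair by Allendorf et al.~\cite{AMPTW}, reduced this to $O(n)$ in the same range. The paper~\cite{AGW} also achieves expected time $O(M)$ whenever $\Delta^4=O(M)$, and Riordan and Wormald~\cite{RW} achieve it for regular graphs of degree $O(\sqrt n)$. A recent preprint of OpenAI~\cite{OAI} proves that the switch chain mixes within $2n^8$ steps for every graphical sequence and gives an exact sampler with polynomial expected time. The remaining question is therefore how widely nearly linear time is possible.

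The exponent $\gamma=2$ is critical. Independent power-law degrees with $\gamma<2$ are asymptotically almost surely (a.a.s.) not graphical, while for $\gamma=2$ they are graphical with probability bounded away from zero~\cite{AL}. In the latter case there are vertices of degree $\Theta(n)$, and the two sides of the Erd\H os--Gallai inequalities agree to leading order over a long range. For $1<\gamma<2$ one has to cut the degrees off at order $n^{1/\gamma}$~\cite{BKHJ,VSCC}. We treat all these cases through one condition. Write $T_k$ for the sum of the $k$ largest terms of $\dd$.

\begin{definition}
Let $0<\eps\le1/4$. A sequence $\dd$ of nonnegative integers has \emph{slack} $\eps$ if
\begin{equation}\label{slack}
(1+\eps)T_k\le k(j-1)+\max\{0,(1-\eps)M-T_j\}\qquad\text{for all }1\le k\le j\le n.
\end{equation}
\end{definition}

For $\eps=0$ these are the Erd\H os--Gallai inequalities. Appending zeros to $\dd$ preserves the condition. Our main result is the following.

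\begin{thm}\label{main}
There are absolute constants $c,C>0$ and an algorithm with the following property. Given $\eps\ge M^{-c}$ and a sequence $\dd$ of positive integers with even sum $M$ and slack $\eps$, it outputs an exactly uniform element of $\G(\dd)$ in expected time $O\big(M(\eps^{-1}\log M)^C\big)$.
\end{thm}

The bound includes all preprocessing. By the next theorem, it is $M\log^{O(1)}n$ for power laws of every exponent.

\begin{thm}\label{power}
\begin{enumerate}
\item[(a)] For large $n$, every plib sequence with parameter $\gamma>2$ has slack $1/4$.
\item[(b)] Let the $d_i$ be i.i.d.\ with $\pr(d_i=k)\propto k^{-2}$ for $k\ge1$, and condition on $\dd$ being graphical. Then a.a.s.\ $M\le n\log^2n$ and $\dd$ has slack $1/(2\log^3n)$.
\item[(c)] Fix $1<\gamma<2$ and $\alpha>0$, and let the $d_i$ be i.i.d.\ with $\pr(d_i=k)\propto k^{-\gamma}$ for $1\le k\le\alpha n^{1/\gamma}$. There is a constant $\alpha_\gamma\in(0,\infty)$ such that a.a.s.\ $\dd$ is not graphical if $\alpha>\alpha_\gamma$, and has slack $\eps(\alpha,\gamma)>0$ if $\alpha<\alpha_\gamma$.
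\end{enumerate}
\end{thm}

The algorithm changes the degrees one unit at a time, holding a uniform sample throughout. Each change is made by the following procedure. Graphs are stored with each neighbourhood in a balanced search tree, and with the vertices in a search tree ordered by degree.

\begin{thm}\label{update}
Let $\dd$ have even sum $M\ge\max\{n,C\}$, slack $\eps\ge M^{-c}$ and $\Delta\ge M^{1/4}$. Let $\dd'$ be a sequence of nonnegative integers with $\|\dd'-\dd\|_1=2$. There is a procedure that takes a uniform element of $\G(\dd)$, runs in expected time $O((\eps^{-1}\log M)^C)$, and aborts with probability at most $M^{-2}$. Conditional on not aborting, its output is uniform on $\G(\dd')$.
\end{thm}

The exponent $C$ is large, and for $\gamma>2.8811$ the sampler of~\cite{AGW,AMPTW} remains faster. One would like nearly linear time for every graphical sequence, and we do not prove this. Removing the slack hypothesis for plib sequences with $\gamma=2$ would already give time $N^2\log^{O(1)}N$ for all sequences on $N$ vertices. Indeed, any such sequence becomes plib with $\gamma=2$ on adding one dominating vertex and $N^2$ leaves attached to it.

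Several ingredients come from earlier work. We use the f- and b-rejections of~\cite{MW,GW}. After a rejection we keep the unexamined part of the sample, as in the randomness recycler of Fill and Huber~\cite{FH} and in dynamic sampling~\cite{FVY}. Rejection probabilities are never computed. We use a Bernoulli race~\cite{DHKN} and sample directly from the invalid switchings, as in~\cite{KL,RW}. Edge weights between vertices of large degree have the maximum entropy form of~\cite{BH,CDS}. The fact that the difference between a fractional and an integral solution is Eulerian was exploited in~\cite{GKK,NPS}, and random pairing of the edges in a symmetric difference is familiar from canonical paths~\cite{KTV}. What is new is a weighted family of long switchings whose total weight is almost the same at \emph{every} graph, with a deviation that can be estimated from very few adjacencies.

Section~\ref{general} describes the method and Section~\ref{step} constructs the switching step. Theorems~\ref{update}, \ref{main} and~\ref{power} are proved in Sections~\ref{pfupdate}--\ref{pfpower}. The technical lemmas are proved in the Appendix.

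\section{General description}\label{general}

Let $\dd$ be as in Theorem~\ref{update}, and fix a vertex $o$ with $d_o\ge M^{1/4}$. The letter $B$ denotes a bound $(\eps^{-1}\log M)^{O(1)}$ with an absolute exponent, which may change from line to line. Put
\[
D=\lceil\eps^{-1}\log M\rceil^{4A}.
\]
No exponent in any $B$ depends on the absolute constant $A$, and we choose $A$ last, so that $D^{1/4}$ is much larger than every $B$. Taking $c$ small and $M$ large, we may assume that every fixed power of $D$ that occurs is at most $M^{1/8}$.

A \emph{state} $(\rr,F)$ consists of a degree sequence and a set of forbidden vertex pairs. Let $\G(\rr,F)$ be the set of graphs in $\G(\rr)$ with no edge in $F$. The algorithm maintains a state and a graph $X$ that is uniform on $\G(\rr,F)$, conditional on everything recorded so far. The state is \emph{admissible} if $\|\rr-\dd\|_1\le D$, $|F|\le D^{1/4}$, and $r_u\ge\sqrt D/2$ for each end $u$ of a pair in $F$.

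A switching step changes the degrees of $o$ and one other vertex by $\pm1$. It is occasionally rejected, but a rejection exposes only a few pairs.

\begin{lemma}\label{switch}
Let $v\ne o$, $s,t\in\{\pm1\}$ and $\rr'=\rr+s\ee_v+t\ee_o$, where $\ee_u$ is a unit vector and both $(\rr,F)$ and $(\rr',F)$ are admissible. There are a rational $\mu>0$, computable in time $D^{O(1)}$ without looking at $X$, and a procedure ${\rm Step}(v,s,t)$ with expected time $D^{O(1)}$, such that the following hold when $X$ is uniform on $\G(\rr,F)$.
\begin{enumerate}
\item[(a)] For each $X'\in\G(\rr',F)$, the step accepts and returns $X'$ with probability $\mu/|\G(\rr,F)|$.
\item[(b)] Otherwise it rejects. It then names one of $\G(\rr,F)$ and $\G(\rr',F)$, and returns a graph in that set and a list of edges and non-edges. Given the set and the list, the graph is uniform among the members of the set that agree with the list.
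\item[(c)] The probability of rejection is at most $B(1+|F|\sqrt D)/D$. For some $q\le B$ independent of $F$, the probability of rejecting with a list longer than $q$ is at most $M^{-4}$.
\end{enumerate}
\end{lemma}

After a rejection we delete the exposed edges and forbid the exposed pairs. Further switching steps then undo this damage, and they are unlikely to be rejected in turn.

\section{The switching step}\label{step}

Let ${\bf m}$ be whichever of $\rr,\rr'$ has the larger entry at $v$, and let $V=\{u:m_u>0\}$. A vertex of $V$ is \emph{heavy} if $m_u>D$ and \emph{light} otherwise. Write $\HH$ and $\LL$ for the two sets, noting that $o\in\HH$. We divide $V$ into $O(D\log M)$ \emph{classes}: light vertices by degree, and heavy vertices by degree intervals of ratio $1+1/D$.

\subsection{Specifying the weights}

Suppose that we are given numbers $x_z>0$ for $z\in\HH$, and $\lambda>0$. A \emph{template} of size $k$ consists of a set $Y\subseteq\HH$ and $i=k-|Y|$ \emph{tokens}. Its weight is $(\lambda^i/i!)\prod_{z\in Y}x_z$. The total weight of the templates of size $k$ is
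\[
E_k=[y^k]\ e^{\lambda y}\prod_{z\in\HH}(1+x_zy).
\]
For $u\in\LL$ put $x_u=E_{m_u-1}/E_{m_u}$, and let $\rho=\lambda/\sum_{u\in\LL}x_u$. Put $\xi_z=x_z$ for heavy $z$ and $\xi_z=\rho x_z$ for light $z$. If $\LL=\emptyset$, everything involving $\lambda$, $\rho$ or $E_k$ is omitted.

For light $u$, let $Y_u$ be a template of size $m_u$ drawn in proportion to weight. Each token is labelled independently, by $z\in\LL$ with probability $\xi_z/\lambda$, and each heavy element is its own label. Thus $Y_u$ is a model for the neighbourhood of $u$. Define a symmetric matrix on $V$, including its diagonal, by
\[
p_{uz}=\begin{cases}x_ux_z/(1+x_ux_z)&u,z\in\HH,\\ \pr(z\in Y_u)&u\in\LL,\ z\in\HH,\\ \rho x_ux_z&u,z\in\LL.\end{cases}
\]
Let $\delta_u=\sum_zp_{uz}$. For light $u$, the entry $p_{uz}$ is the expected number of elements of $Y_u$ labelled $z$, so $\delta_u=m_u$. The weights are \emph{balanced} if $|\rho-1|\le1/D$ and $|\delta_u-m_u|\le2m_u/D$ for all heavy $u$.

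\begin{lemma}\label{compute}
Balanced rational weights, constant on classes, can be computed in time $D^{O(1)}$.
\end{lemma}

Write $\br y=\min\{y,1/y\}$ and $\bar p_{uz}=\min\{p_{uz},1-p_{uz}\}$. The next lemma collects the consequences of the slack.

\begin{lemma}\label{weights}
All balanced weights have the following properties.
\begin{enumerate}
\item[(a)] $|\log x_u|\le B$ for all $u$, and $x_u\le M^{-1/4}$ for light $u$.
\item[(b)] $p_{uz}\le Bm_um_z/M$.
\item[(c)] $E_k/E_{k+1}\le BE_{k-1}/E_k$ for $1\le k\le D$.
\item[(d)] $\bar p_{uz}\ge\br{x_ux_z}/B$ and $\sum_z\bar p_{uz}\ge m_u/B$.
\item[(e)] For all $g^+,g^-\in\mathbb R^V$ there is $\bar g\in\mathbb R$ with
\[
\sum_um_u\big((g^+_u-\bar g)^2+(g^-_u-\bar g)^2\big)\le B\sum_{u,z}\bar p_{uz}(g_u^+-g_z^-)^2.
\]
\end{enumerate}
\end{lemma}

\subsection{The alternating walk}

Let $X\in\G(\rr,F)\cup\G(\rr',F)$. If $v$ is light and has degree $m_v-1$ in $X$, add a \emph{dummy} edge $vo$, possibly parallel to a real one. Every light vertex $u$ now has exactly $m_u$ edges. An edge is \emph{plain} if it is the dummy or has two light ends.

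We define weighted \emph{arcs} of type $+$ (insertion) and type $-$ (deletion). Let $(u,z)\in V^2$, allowing $u=z$.
\begin{itemize}
\item If $u,z$ are not both light, there is a deletion arc $u\to z$ of weight $1-p_{uz}$ when $uz$ is a real edge, and an insertion arc $u\to z$ of weight $p_{uz}$ otherwise.
\item If both are light, there is always an insertion arc $u\to z$ of weight $p_{uz}$.
\item Each plain edge gives a deletion arc of weight $1$ in each direction.
\end{itemize}
An arc $a$ and its reverse $\bar a$ have the same type and weight $w(a)$. Let $Z_u^\pm$ be the total weight of the arcs of type $\pm$ leaving $u$, and $W$ the total weight of all arcs. Then $Z_u^+-Z_u^-=\delta_u-\deg u$, with the dummy counted in the degree. This is a known number, zero for light $u$ and of size at most $4m_u/D$ for heavy $u$. With Lemma~\ref{weights}(d) we get, for every $X$,
\begin{equation}\label{Z}
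m_u/B\le Z_u^\pm\le2m_u,\qquad M/B\le W\le8M.
\end{equation}

The walk is a Markov chain $P$ on arcs. Having entered $u$ along $a$, it leaves along an arc $a'$ of the opposite type. If $u$ is heavy, it chooses $a'$ in proportion to $w(a')$.

That rule is too inaccurate at a light vertex $u$, so there we compare the edges at $u$ with $Y_u$. Cancel each non-plain edge $uz$ with $z\in Y_u$ against that element of $Y_u$. Call the remaining edges \emph{old} and the remaining elements \emph{new}. There are equally many of each, say $\nu$. For an edge $e$ at $u$ and a vertex $z$, put
\[
\phi_u(e,z)=\ex\Big[\frac{{\bf 1}\{e\text{ is old}\}\cdot\#\{\text{new elements labelled }z\}}{\nu}\Big],\qquad 0/0=0.
\]
Summing over $z$ gives the weight of the deletion arc on $e$, and summing over $e$ gives the weight of the insertion arc on $uz$. If one of $a,a'$ deletes $e$ and the other inserts $uz$, set $P(a,a')=\phi_u(e,z)/w(a)$.

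At every vertex $u$ we then have the reversal identity
\begin{equation}\label{rev}
w(a)P(a,a')=\psi\,w(a')P(\bar a',\bar a),\qquad \psi=Z_u^{{\rm type}(a)}/Z_u^{{\rm type}(a')},
\end{equation}
where $\psi=1$ for light $u$ and $|\psi-1|\le B/D$ for heavy $u$.

\subsection{Switchings}

Let $X\in\G(\rr,F)$. Choose an arc $a_0$ of type $-s$ entering $v$. If $v$ is light, take the dummy arc when $s=1$ and the insertion loop at $v$ when $s=-1$. If $v$ is heavy, the choice has no effect on the walk. A \emph{path} $\pi=(a_1,\dots,a_j)$ is a continuation of the walk from $a_0$ whose last arc enters $o$ and has type $t$. Denote its vertices by $v=v_0,v_1,\dots,v_j=o$. Its weight is
\[
K(X,\pi)=\beta_j\,\frac W{Z_o^t}\prod_{i=1}^jP(a_{i-1},a_i),\qquad\beta_j=\pr\big(20+{\rm Bin}(\ell,1/2)=j\big),
\]
where $\ell\le B$ is specified in Lemma~\ref{mix}.

The path is \emph{valid} if it repeats no light vertex and no pair, uses no loop and no pair of $F$, and inserts no edge already in $X$. A valid path does not use the dummy. Performing its insertions and deletions gives a graph $X'\in\G(\rr',F)$. All these definitions also apply to $X'$, with $(-s,-t)$ in place of $(s,t)$. The same vertex sequence is a valid path in $X'$, and it leads back to $X$. So valid pairs $(X,\pi)$ and $(X',\pi)$ correspond bijectively. Define the forward and backward totals
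\[
f(X)=\sum_{\pi\text{ valid}}K(X,\pi),\qquad b(X')=x_v^{-s}x_o^{-t}\sum_{(X,\pi)\text{ valid, leading to }X'}K(X,\pi).
\]

A \emph{probe} of a graph either tests one pair for adjacency or returns a uniformly random neighbour of a given vertex. A randomised procedure that sees the graph only through probes is \emph{short} if, on every graph, it has expected time $D^{O(1)}$ and makes at most $B$ probes with probability at least $1-BM^{-6}$. An \emph{$\alpha$-estimator} of a function of the graph is a short procedure whose output always lies in $[-\alpha,\alpha]$ and has that function as its exact mean.

\begin{lemma}\label{totals}
The functions $f-1$ and $b-1$ have $\theta$-estimators, where $\theta=B(1+|F|\sqrt D)/D\le1/2$ and the bound on the number of probes does not depend on $F$. A valid path can be drawn with probability $K(X,\pi)/f(X)$ in expected time $D^{O(1)}$.
\end{lemma}

\subsection{f-rejection and b-rejection}

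A \emph{test} of $g\in\{f,b\}$ has three outcomes. With probability $(1-\theta)/(1+\theta)$ it returns \emph{pass} without probing. Otherwise it runs the estimator of $g-1$, obtains $y$, and returns \emph{plus} with probability $(\theta+y)/(2\theta)$ and \emph{minus} otherwise. Thus \emph{plus} has probability $(\theta+g-1)/(1+\theta)$. The procedure ${\rm Step}(v,s,t)$ is as follows.
\begin{enumerate}
\item[(i)] Test $f$ on $X$. On \emph{minus}, perform an f-rejection: return $X$ and the pairs probed in this test.
\item[(ii)] Draw a valid $\pi$ with probability $K(X,\pi)/f(X)$ and apply it to obtain $X'$.
\item[(iii)] Test $b$ on $X'$ until the outcome is not \emph{minus}. On \emph{pass}, accept $X'$. On \emph{plus}, perform a b-rejection: return $X'$ and the pairs probed in the last test.
\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{switch}]
A graph $X$ survives (i) with probability $f(X)/(1+\theta)$. Hence $X'$ is reached in (ii) with probability
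\[
\frac{x_v^sx_o^t\,b(X')}{(1+\theta)|\G(\rr,F)|}.
\]
It is then accepted with probability $(1-\theta)/b(X')$. This proves (a), with $\mu=x_v^sx_o^t(1-\theta)/(1+\theta)$.

The \emph{transcript} of a test consists of its random choices and the answers to its probes. Since the degrees are fixed, a transcript has the same probability on all graphs that agree with its answers, and probability zero on the others. This gives (b) for an f-rejection. In (iii), the probability of ending with a given \emph{plus} transcript is its probability in a single test multiplied by $(1+\theta)/b(X')$. The factor $b(X')$ cancels again, giving (b) for a b-rejection.

Each kind of rejection has probability at most $2\theta$, and the expected number of tests is at most $4$. So (c) and the time bound follow from Lemmas~\ref{compute} and~\ref{totals}.
\end{proof}

\section{Proof of Theorem~\ref{update}}\label{pfupdate}

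Start from the state $(\dd,\emptyset)$. Until the state is $(\dd',\emptyset)$, perform a release if $F\ne\emptyset$ and an adjustment otherwise.

\medskip\noindent\emph{Adjustment.} Choose $v\ne o$ with $r_v\ne d_v'$, and let $s$ be the sign of $d'_v-r_v$. If there is no such vertex, take any $v\ne o$ and $s=1$. Let $t=-1$ if $r_o>d'_o$ and $t=1$ otherwise. Run ${\rm Step}(v,s,t)$.

\medskip\noindent\emph{Release.} Take $uz\in F$ with $u\ne o$. If $z=o$, consider the single step ${\rm Step}(u,-1,-1)$. Otherwise consider ${\rm Step}(u,-1,1)$ followed by ${\rm Step}(z,-1,-1)$. Let $\mu$ be the product of the constants of these steps. With probability $\mu/(1+\mu)$, leave $X$ unchanged. Otherwise run the steps and, if they accept, add the edge $uz$. Unless there was a rejection, remove $uz$ from $F$. The branch taken is not recorded.

\medskip\noindent\emph{Recycling.} A rejection ends the current operation. Abort if its list is longer than $q$, or if it is rejection number $R=\lceil3\log_2M\rceil$. Otherwise delete the listed edges from the returned graph and add all listed pairs to $F$. Then, as long as some end $u$ of a pair in $F$ has degree less than $\sqrt D$, \emph{isolate} $u$: record and delete all its edges, and remove from $F$ the pairs containing it. Let $\rr$ be the resulting degree sequence.

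\medskip\noindent{\bf Uniformity.} We check that $X$ stays uniform on $\G(\rr,F)$ given the record. For an accepted adjustment this is Lemma~\ref{switch}(a). In a release, each graph in $\G(\rr,F\setminus\{uz\})$ arises with probability $\mu/((1+\mu)|\G(\rr,F)|)$. Those without $uz$ come from the first branch, and those with $uz$ come from the second, by Lemma~\ref{switch}(a). In recycling, Lemma~\ref{switch}(b) gives a uniform graph conditioned on some edges and non-edges, and deleting the known edges is a bijection onto the new set $\G(\rr,F)$. The same holds for an isolation. The decision to abort depends only on the record, so the output is uniform conditional on not aborting.

\medskip\noindent{\bf Running time.} At most $Rq$ pairs ever enter $F$, so there are at most $2Rq$ isolations and at most $Rq+R\le B$ releases. Consider the distance $\|\rr-\dd'\|_1$. A rejection raises it by at most $2q+4$, and an isolation by at most $2\sqrt D$. A completed release leaves it unchanged. An accepted adjustment never raises it. Since $\rr$ and $\dd'$ have even sums, one of any two consecutive accepted adjustments lowers it by $2$.

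The distance is therefore always at most $B\sqrt D$, every state used is admissible, and there are at most $B\sqrt D$ adjustments. Hence the expected time is $D^{O(1)}$.

Adjustments have $F=\emptyset$ and releases have $|F|\le B$. By Lemma~\ref{switch}(c), given any record, the probability that a further rejection ever occurs is at most
\[
B\sqrt D\cdot B/D+B\cdot B/\sqrt D\le1/2.
\]
So the procedure aborts with probability at most $2^{-R}+B\sqrt D\,M^{-4}\le M^{-2}$.\qed

\section{Proof of Theorem~\ref{main}}

Bounded $M$ is handled by enumeration. Put $h=\lceil M^{1/4}\rceil$. If $\Delta<h$, use~\cite[Theorem~1]{AGW}, which gives an exactly uniform sample in expected time $O(M)$ when $\Delta^4=O(M)$.

Otherwise let $d_1=\Delta$. Give vertex $1$ degree $h$, give vertices $2,\dots,n$ degree $1$, and add $M-h-n+1$ auxiliary vertices of degree $1$. A uniform graph with these degrees is a random star together with a random perfect matching of the remaining vertices. Now repeatedly apply Theorem~\ref{update}, each time lowering an auxiliary degree to $0$ and raising a degree that is still below its target. Fewer than $M$ updates lead to $\dd$.

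Every intermediate sequence has sum $M$, and the sum of its $k$ largest terms is at most that of $\dd$ padded with zeros. So it has slack $\eps$, by~\eqref{slack}. An attempt aborts with probability at most $1/M$, in which case we start again. A completed attempt is exactly uniform, and the time bound follows.\qed

\section{Proof of Theorem~\ref{power}}\label{pfpower}

Order the degrees so that $d_1\ge\dots\ge d_n$, and put $\Gamma_{kj}=k(j-1)+M-T_j-T_k$. Inequality~\eqref{slack} holds for $(k,j)$ if $j>2\Delta$, and also if $\Gamma_{kj}\ge2\eps M$.

\medskip\noindent(a) We have $d_i\le(Kn/i)^{1/(\gamma-1)}$, so $\Delta=o(n)$ and $T_{2\Delta}=o(n)$. As $M\ge n$, for $j\le2\Delta$ we get $T_k\le T_j\le M/3$. This gives~\eqref{slack} with $\eps=1/4$.

\medskip\noindent(b) The sequence is graphical with probability bounded away from zero~\cite[Theorem, part~(c)]{AL}, so it suffices to bound unconditional probabilities. A.a.s.\ $d_2\ge n/\sqrt{\log n}$. Truncation at $n^2$ and Markov's inequality give $M\le n\log^2n$ a.a.s.

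Let $\Gamma=\min_{k\le j}\Gamma_{kj}$. Then $\Gamma+d_1$ is a function of $d_2,\dots,d_n$. Condition on the first position of the maximum in the unordered sample, and on all the other values. Then $d_1$ has its original law conditioned on $d_1\ge d_2$ or on $d_1>d_2$, so its point probabilities are $O(1/d_2)$. Hence $\pr(0\le\Gamma<n/\log n)=o(1)$. Graphical sequences have $\Gamma\ge0$, and (b) follows.

\medskip\noindent(c) Put $N=\alpha n^{1/\gamma}$, $\kappa=\alpha^{-\gamma}/\zeta(\gamma)$ and
\[
I(s)=\int_0^s(1+(\gamma-1)y)^{-1/(\gamma-1)}\,dy,\qquad I(\infty)=\frac1{2-\gamma}.
\]
For fixed $0<y<1$, the number of degrees above $yN$ is binomial with mean asymptotic to $\kappa N(y^{1-\gamma}-1)/(\gamma-1)$. Also $\ex M\sim\kappa N^2I(\infty)$ and ${\rm Var}\,M=O(N^3)$. By monotonicity, $T_k/(\kappa N^2)-I(k/(\kappa N))\to0$ in probability, uniformly in $k$. So, uniformly for bounded $s=k/(\kappa N)$ and $t=j/(\kappa N)$, a.a.s.
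\begin{equation}\label{limit}
\Gamma_{kj}/(\kappa N^2)=\kappa st+I(\infty)-I(s)-I(t)+o(1).
\end{equation}
Define
\[
\kappa_\gamma=\sup_{0<s\le t}\frac{I(s)+I(t)-I(\infty)}{st},\qquad\alpha_\gamma=(\zeta(\gamma)\kappa_\gamma)^{-1/\gamma}.
\]
The supremum is positive. It is finite because the numerator is at most $s$, and is negative for small $t$.

If $\alpha>\alpha_\gamma$, then $\kappa<\kappa_\gamma$ and a.a.s.\ some $\Gamma_{kj}$ is negative. If $\alpha<\alpha_\gamma$, the limit in~\eqref{limit} is continuous and positive on the compact set $0\le s\le t\le2/\kappa$. So for some constant $\eps>0$, a.a.s.\ $\Gamma_{kj}\ge2\eps M$ whenever $j\le2N$. Larger $j$ satisfy $j>2\Delta$.\qed

\section*{Appendix}

Write $\delta(S)=\sum_{u\in S}\delta_u$, and similarly $m(S)$. For balanced weights, $M/2\le\delta(V)\le2M$. Let $\emptyset\ne S\subseteq J\subseteq V$ have sizes $k$ and $j$. Then $\delta(S)\le(1+2/D)(T_k+D)$ with $T_k\ge M^{1/4}$, and $\delta(V\setminus J)\ge M-T_j-\eps M/2$. So~\eqref{slack} gives
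\begin{equation}\label{EG}
(1+\eps/2)\,\delta(S)\le|S||J|+\max\{0,\delta(V\setminus J)-\eps M/2\}.
\end{equation}
The same inequality holds with $m$ in place of $\delta$.

\begin{proof}[\bf Proof of Lemma~\ref{weights}]
Let $E_k^z$ be $E_k$ with the heavy vertex $z$ omitted, so that $E_k=E^z_k+x_zE^z_{k-1}$. Both sequences are log-concave, being convolutions of log-concave sequences. Taking mediants gives
\begin{equation}\label{med}
E_{k-1}/E_k\le E^z_{k-1}/E^z_k\le E_k/E_{k+1}.
\end{equation}
For light $u$ of degree $k$ we have $p_{uz}=x_zE^z_{k-1}/E_k\le x_ux_z$ and $p_{uz}/(1-p_{uz})=x_zE^z_{k-1}/E^z_k\ge x_ux_z$.

\medskip\noindent\emph{Light weights.} Let $S$ consist of the $D$ heavy vertices of largest weight, or all of them if there are fewer. Put $\Lambda=\lambda+\sum_{z\in\HH\setminus S}x_z$. For $k\le D+1$,
\[
kE_k=\lambda E_{k-1}+\sum_{z\in\HH}x_zE^z_{k-1}\ge\Lambda E_{k-1},
\]
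because a template of size $k-1$ contains at most $D$ heavy vertices. Apply~\eqref{EG} with $J=S$. The maximum cannot vanish, since $\delta(V)\ge M/2$. Hence
\[
\eps M/4\le\delta(V\setminus S)-\delta(S)\le\sum_{u,z\notin S}p_{uz}\le8\Lambda^2.
\]
So $E_{k-1}/E_k\le M^{-1/4}$ for $k\le D+1$, which gives the second claim of (a). For all pairs we now have
\begin{equation}\label{pb}
\tfrac12\min\{1,x_ux_z\}\le p_{uz}\le2\min\{1,x_ux_z\},\qquad1-p_{uz}\le1/(x_ux_z).
\end{equation}

\noindent\emph{The main estimate.} Put $x_*=\max\{1,\max_ux_u\}$ and
\[
U(y)=\sum_u\br{yx_u}\le N(y)=\sum_u\min\{1,yx_u\}.
\]
By~\eqref{pb}, $\delta_u/2\le N(x_u)\le2\delta_u$. We claim that
\begin{equation}\label{key}
M/B\le U(y)U(1/y)\le N(y)N(1/y)\le4M\qquad(1/x_*\le y\le x_*).
\end{equation}
The last inequality follows from~\eqref{pb} term by term. For the first, assume $y\ge1$ by symmetry. Let $L=8/\eps$, $S=\{u:x_u\ge Ly\}$ and $J=\{u:x_u\ge L/y\}$.

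We first show that $\delta(V\setminus J)>\eps M/2$. This is clear if $J$ is empty. Otherwise $J$ contains a vertex $z$ of largest weight, and $x_z\ge y$. So $\delta_z\ge(1-1/L)|J|$ by~\eqref{pb}, and~\eqref{EG} for $\{z\}\subseteq J$ forces the maximum to be positive. Now~\eqref{EG} gives
\[
\eps M/2\le|S||J|-\delta(S)+\delta(V\setminus J)=\sum_{u\in S,\,z\in J}(1-p_{uz})+\sum_{u\notin S,\,z\notin J}p_{uz},
\]
and this also holds for $S=\emptyset$. By~\eqref{pb}, each term is at most $2L^4\br{x_u/y}\br{yx_z}$. This proves~\eqref{key}. Since $U(y)=N(y)$ for $y<1/x_*$, it follows that
\begin{equation}\label{UN}
U(y)\ge N(y)/B\qquad(0<y\le x_*).
\end{equation}

\noindent\emph{Part (b).} Let $x_u\ge x_z$ and $y=\max\{1,x_u\}$. If $x_ux_z\ge1$, then $N(x_u)N(x_z)\ge N(y)N(1/y)$. Otherwise $x_u\le y$ and $x_z\le1/y$, and concavity of $N$ gives $N(x_u)N(x_z)\ge x_ux_zN(y)N(1/y)$. Now apply~\eqref{pb} and~\eqref{key}.

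\medskip\noindent\emph{Part (c).} Let $y^2=E_{k-1}/E_{k+1}\le1$ and $\sigma^2=E_{k-1}E_{k+1}/E_k^2$. Take a random variable $Q$ with $\pr(Q=i)\propto E_iy^i$. It is a sum of independent variables: a Poisson variable of mean $\lambda y$, and Bernoulli variables with odds $yx_z$. Hence ${\rm Var}\,Q\ge U(y)/4$ and $\ex Q\le2N(y)$. Log-concavity gives $\pr(Q=k\pm i)\le\sigma^i$. If $\sigma\le1/10$, this implies ${\rm Var}\,Q\le4\sigma$ and $\ex Q\ge1/2$. So $\sigma\ge1/B$ by~\eqref{UN}.

\medskip\noindent\emph{Part (d).} For light $u$ and heavy $z$, the odds $p_{uz}/(1-p_{uz})$ lie between $x_ux_z$ and $Bx_ux_z$, by~\eqref{med} and (c). This gives the first claim for such pairs, and it is immediate for the others. The second claim follows from~\eqref{UN} with $y=x_u$.

\medskip\noindent\emph{Part (a).} Let $\mathcal T$ be the set of integer powers of $2$ in $[1/x_*,x_*]$. Fix $u,z$ and put $\omega=\br{x_ux_z}$. The product $\br{x_u/y}\br{yx_z}$ equals $\omega$ for $y$ between $x_u$ and $1/x_z$, and decays geometrically along $\mathcal T$ outside that interval. Its sum over $\mathcal T$ is thus $O(\omega\log(e/\omega))=O(\omega\log M+M^{-2})$. Summing over $u,z$ and using~\eqref{key} gives $|\mathcal T|M/B=O(M\log M)$. So $|\mathcal T|\le B$ and $\log x_*\le B$. The lower bound on $x_u$ follows from $1/2\le\delta_u\le2|V|x_*x_u$.

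\medskip\noindent\emph{Part (e).} Let $\mathcal E$ be the sum on the right of (e). For $y\in\mathcal T$ define the probability vector $\alpha^y_u=\br{x_u/y}/U(1/y)$, and put $c_y=\sum_z\alpha_z^{1/y}g_z^-$. Since $\br{x_ux_z}\ge\br{x_u/y}\br{yx_z}$, part (d) and~\eqref{key} give $\bar p_{uz}\ge(M/B)\alpha_u^y\alpha_z^{1/y}$. Hence
\begin{equation}\label{scale}
\sum_u\alpha_u^y(g_u^+-c_y)^2+\sum_z\alpha_z^{1/y}(g_z^--c_y)^2=\sum_{u,z}\alpha_u^y\alpha_z^{1/y}(g_u^+-g_z^-)^2\le B\mathcal E/M.
\end{equation}
As $\alpha^{2y}\le4\alpha^y$, we get $(c_y-c_{2y})^2\le B\mathcal E/M$ whenever $y,2y\in\mathcal T$. Since $|\mathcal T|\le B$, the bound in~\eqref{scale} survives when every $c_y$ is replaced by $\bar g=c_1$.

It remains to find, for each $u$, some $y\in\mathcal T$ with $\alpha^y_u\ge m_u/(BM)$, and then to sum over $\mathcal T$. By~\eqref{key}, $\alpha_u^y\ge\br{x_u/y}N(y)/(4M)$. Take $y$ within a factor $2$ of $x_u$ if possible. Otherwise $x_u<y=\min\mathcal T<2/x_*$, and $(x_u/y)N(y)\ge N(x_u)/2$.
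\end{proof}

\begin{proof}[\bf Proof of Lemma~\ref{compute}]
Write $x_u=e^{\vartheta_u}$ for heavy $u$, with $\vartheta$ constant on classes, and let
\[
\Phi(\vartheta,\lambda)=\frac12\sum_{u,z\in\HH}\log(1+x_ux_z)+\sum_{u\in\LL}\log E_{m_u}-\frac{\lambda^2}2-\sum_{u\in\HH}m_u\vartheta_u.
\]
This is convex in $\vartheta$. We have $\partial_\lambda\Phi=\sum_{u\in\LL}x_u-\lambda$, which is positive for small $\lambda$, and $\partial_\lambda^2\Phi\le-1$ by log-concavity of $E_k$. So $\Psi(\vartheta)=\max_\lambda\Phi$ is smooth and convex, and $\rho=1$ at the maximising $\lambda$. The partial derivative of $\Psi$ for a class $S$ is $\delta(S)-m(S)$.

To see that $\Psi$ has a minimum, put $S_y=\{u\in\HH:\vartheta_u>y\}$ and $S'_y=\{u\in\HH:\vartheta_u<-y\}$. Take $\lambda=1$. Bound $\log(1+x_ux_z)$ below by $\max\{0,\vartheta_u+\vartheta_z\}$, and bound $E_{m_u}$ below by the weight of the template containing the largest positive $\vartheta_z$, at most $m_u$ of them. This gives
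\[
\Psi(\vartheta)+\sum_{u\in\LL}\log m_u!\ge\int_0^\infty\Big(|S_y||\HH\setminus S_y'|+\sum_{u\in\LL}\min\{m_u,|S_y|\}-m(S_y)+m(S'_y)\Big)dy.
\]
The integrand equals $|S_y||J|+m(V\setminus J)-m(S_y)$, where $J=(\HH\setminus S_y')\cup\{u\in\LL:m_u>|S_y|\}$. It is at least $1$ if $S_y\ne\emptyset$, by~\eqref{EG} for $m$, and it equals $m(S_y')$ otherwise. So the integral is at least $\|\vartheta\|_\infty$, and a minimiser exists. Its weights are balanced, so it satisfies $\|\vartheta\|_\infty\le B$ by Lemma~\ref{weights}(a).

On the box $\|\vartheta\|_\infty\le B+1$, the maximising $\lambda$ satisfies $1/E_1\le\lambda$ and $\lambda^2=\sum_{u\in\LL}\lambda x_u\le2M$. So $|\log\lambda|\le B$. The first and second derivatives of $\Phi$ involve only means and covariances of counts, and powers of $\lambda$. Hence they, and those of $\Psi$, are bounded by $e^B$.

The function $\Psi$ has $O(D\log M)$ variables. From the class sizes and degree sums, it can be evaluated to accuracy $2^{-i}$ in time $(Di)^{O(1)}$, by truncated polynomial multiplication and bisection on $\lambda$. The ellipsoid method~\cite{GLS} minimises a convex function on a box in time polynomial in the dimension and the number of bits required. We thus come within $e^{-B}$ of the minimum in time $D^{O(1)}$, close enough that each partial derivative has size at most $1/10$. Rounding the $x_u$ and $\lambda$ to $B$ bits gives balanced weights.
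\end{proof}

\subsection*{Estimators}

All the quantities $Z_u^\pm$, $W$, $\phi_u$, and the entries of the first $M$ powers of $P$, can be computed exactly from the whole graph in time $M^{O(1)}$. For $\phi_u$ this is done by polynomial multiplication. Fix an absolute constant $A_0\ge6$ such that each exact computation below takes time at most $M^{A_0}$, and put $\eta=M^{-A_0}$.

If such a quantity $g$ satisfies $|g|\le\alpha\eta$, then it has an $\alpha$-estimator: with probability $\eta$ compute $g$ and output $g/\eta$, and otherwise output $0$. We call this an \emph{exact correction}. Independent runs of estimators may be added and multiplied. In particular, if each of $g_1,\dots,g_k$ has a $(B/D)$-estimator and $k\le B$, then so does $\prod(1+g_i)-1$.

\begin{lemma}\label{local}
Let $a$ enter $u$ and let $a'$ leave $u$ with the opposite type. Then $P(a,a')=w(a')h/m_u$, where $h\ge1/2$ and $h$ has a nonnegative $B$-estimator. Given $a$, a short procedure samples the next arc. There are nonnegative $B$-estimators for $W/M$, for $M/W$, and for $m_u/Z_u^\pm$ when $u$ is heavy.
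\end{lemma}

\begin{proof}
One probe gives an estimator of $Z_u^\pm/(2m_u)$ with values in $[0,1]$. For $Z_u^+$, draw $z$ with probability $p_{uz}/\delta_u$, by first drawing its class, and test whether the insertion arc exists. For $Z_u^-$, use the weight of a uniformly random edge at $u$. Averaging over a random $u$, drawn in proportion to $m_u$, does the same for $W/(8M)$. Each of these quantities $y$ is at least $1/B$, by~\eqref{Z}. To estimate $1/y=\sum_{i\ge0}(1-y)^i$, take $B$ terms and add an exact correction for the tail. For heavy $u$ we have $h=m_u/Z_u^\pm$, and the same draws sample the next arc by rejection.

Now let $u$ be light with degree $k$, and let the two arcs delete $e$ and insert $uz$. Put $\Xi={\bf 1}\{e\text{ is old}\}\cdot\#\{\text{elements labelled }z\}$, and let $\ex^*$ refer to the law of $Y_u$ biased by $\Xi$. Then
\[
h=\frac{\ex\,\Xi}{w(a)w(a')}\;\ex^*\frac k\nu.
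\]
The first factor and the biased law are known without probes, and the law can be sampled class by class in time $D^{O(1)}$.

A random template is a family of independent log-concave variables conditioned on their sum. Such a family is stochastically increasing in the sum~\cite{Efron} and negatively associated~\cite{JP}. Negative association implies Hoeffding's inequality~\cite{DR}, and shows that the first factor is at least $1$. That factor equals $1$ if $e$ is plain. If $e=uz'$ is not plain, the expected number of elements labelled $z$, given $z'\notin Y_u$, is at most $\xi_zE^{z'}_{k-1}/E^{z'}_k\le Bx_ux_z$, by~\eqref{med} and Lemma~\ref{weights}(c). It is also at most $1$ for heavy $z$. So the first factor is at most $B$, by~\eqref{pb}.

Let $I$ be the set of heavy ends of non-plain edges at $u$. Then $\nu=k-|I\cap Y_u|$ and $\ex\nu=Z_u^-\ge k/B$. Biasing by either or both factors of $\Xi$ fixes at most two elements in or out, and leaves a random template on the rest. By stochastic monotonicity, changing the size of a template by one changes the expected number of its elements in a set by at most one. So the biasing changes $\ex\nu$ by at most $3$. Since $|I|\le k$ and $\nu\ge1$, Hoeffding's inequality shows that under each biased law $k/\nu\le B$, except with probability $\eta^2$.

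To estimate $\ex^*(k/\nu)$, draw the template, and then draw uniformly random elements of it until a new one appears. Each draw costs at most one probe. Output the number of draws, truncated at $B$, plus an exact correction for the truncation.

To sample the next arc after deleting $e$, draw $Y_u$ conditioned on $e$ being old, and take the label of the first new element found in this way. After inserting $uz$, draw $Y_u$ biased by the number of elements labelled $z$, and draw uniformly random edges at $u$ until an old one appears.
\end{proof}

Since $Z_u^+-Z_u^-$ is known, it follows that $\psi-1$ in~\eqref{rev} has a $(B/D)$-estimator.

\begin{lemma}\label{mix}
There is $\ell\le B$ such that, for every $X$ and every set $\mathcal A$ of arcs, any two values of the function $P^{20}\big((I+P)/2\big)^\ell{\bf 1}_{\mathcal A}$ differ by at most $\eta M^{-3}$.
\end{lemma}

\begin{proof}
For a function $g$ on arcs, put $\mathcal E=\sum w(a)P(a,a')(g(a)-g(a'))^2$. Let $g_u^\pm$ be the $w$-weighted mean of $g$ over the arcs of type $\pm$ leaving $u$. By Lemma~\ref{local}, $w(a)P(a,a')\ge w(a)w(a')/(2m_u)$. Expanding the squares about these means and using~\eqref{Z}, we get
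\[
\sum_{a=(u\to z)}w(a)\Big(\big(g(a)-g_u^{{\rm type}(a)}\big)^2+\big(g(a)-g_z^{-{\rm type}(a)}\big)^2\Big)\le B\mathcal E.
\]
For every $(u,z)$ there is an insertion arc $u\to z$ or a deletion arc $z\to u$ of weight at least $\bar p_{uz}$. So $\sum\bar p_{uz}(g_u^+-g_z^-)^2\le B\mathcal E$. Lemma~\ref{weights}(e) and the last display now give
\[
\mathcal V(g):=\min_{\bar g}\sum_aw(a)(g(a)-\bar g)^2\le B\mathcal E.
\]
Subtract a constant from $g$ so that the minimum is at $\bar g=0$. By~\eqref{rev}, $\sum_aw(a)P(a,a')\le(1+B/D)w(a')$. Hence, by Jensen's inequality,
\[
\mathcal V\Big(\frac{g+Pg}2\Big)\le\sum w(a)P(a,a')\Big(\frac{g(a)+g(a')}2\Big)^2\le\Big(1+\frac BD\Big)\mathcal V(g)-\frac{\mathcal E}4\le\Big(1-\frac1B\Big)\mathcal V(g).
\]
Every arc has weight at least $e^{-B}$, by Lemma~\ref{weights}(a,d), so $B$ iterations suffice. Applying $P^{20}$ does not increase the range of a function.
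\end{proof}

\begin{lemma}\label{sym}
If a valid path $\pi$ takes $X$ to $X'$, then $K(X,\pi)=x_v^sx_o^t\,\chi\,K(X',\pi)$, where, given $\pi$, the function $\chi-1$ of $X'$ has a $(B/D)$-estimator.
\end{lemma}

\begin{proof}
Let $u$ be light with degree $k$, and let $I$ be as in the proof of Lemma~\ref{local}. Removing the chosen new element from the template gives
\[
\phi_u(e,z)=\frac{\xi_z}{E_k}\sum_Y\frac{{\rm weight}(Y)}{k-|I\cap Y|}.
\]
The sum is over templates of size $k-1$ that omit $z$ if $z$ is heavy, and omit the heavy end of $e$ if $e$ is not plain. The same sum occurs for the opposite move, made after $e$ has been replaced by $uz$.

We compare the steps of $\pi$ in $X$ and in $X'$. Let $s_i$ be the type of $a_i$ in $X$, and let $\omega_i$ be its weight in $X$ divided by its weight in $X'$. The ratio of the two probabilities for the step leaving $v_i$ is
\[
\begin{cases}
\xi_{v_{i-1}}^{s_i}\,\xi_{v_{i+1}}^{s_{i+1}}/\omega_i&v_i\text{ light},\ i>0,\\
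(x_v\xi_{v_1})^{s}&v_i\text{ light},\ i=0,\\
\omega_{i+1}\,Z_{v_i}^{-s_{i+1}}(X')/Z_{v_i}^{s_{i+1}}(X)&v_i\text{ heavy}.
\end{cases}
\]
The second case uses the weight $1$ of the dummy and the weight $\xi_vx_v$ of the loop.

Collect the factors $\xi$ and $\omega$ by arc. An arc $a_i$ with two light ends contributes $\rho^{s_i}$. Any other arc contributes $x_u^{s_i}$ for each heavy end $u$. Since the types alternate, these powers cancel at interior vertices, and we are left with $x_v^sx_o^t$.

So $\chi$ is a product of at most $B$ factors of the forms $\rho^{\pm1}$, $W(X)/W(X')$, and $Z_u^{\mp}(X')/Z_u^{\pm}(X)$ with $u$ heavy. In each fraction, the numerator minus the denominator is determined by $\pi$. Its size is at most $B$ for $W$, and at most $4m_u/D+B\le Bm_u/D$ for $Z_u$. Probes of $X$ at a heavy vertex can be simulated by a short procedure on $X'$, because the graphs differ in at most $B\le D/4$ known pairs. Lemma~\ref{local} now completes the proof.
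\end{proof}

\begin{proof}[\bf Proof of Lemma~\ref{totals}]
We estimate the total weight of all paths, and subtract that of the invalid ones.

\medskip\noindent\emph{All paths.} Let $\mathcal A$ be the set of arcs of type $t$ entering $o$, and let $g$ be the function in Lemma~\ref{mix}. The total weight of all paths is $Wg(a_0)/Z_o^t$. This differs by at most $\eta/D$ from $\sum_aw(a)g(a)/Z_o^t$, and we treat the difference by an exact correction.

By~\eqref{rev}, the latter sum is the expected product of the factors $\psi$ along a walk that starts on an arc of type $t$ leaving $o$, drawn in proportion to weight, and makes $j$ steps with probability $\beta_j$. So the total weight minus $1$ has a $(B/D)$-estimator.

\medskip\noindent\emph{Generating a path from both ends.} Fix $j$, and an index $1<i<j$ at which the type is $+$. Write $a_i=(u\to z)$. By~\eqref{rev} and Lemma~\ref{local},
\begin{equation}\label{bridge}
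K(X,\pi)=\beta_j\Big[\prod_{l=1}^{i-1}P(a_{l-1},a_l)\Big]\Big[\frac{w(a_j)}{Z_o^t}\prod_{l=i+1}^{j-1}P(\bar a_{l+1},\bar a_l)\Big]\Big[\frac{Wp_{uz}\,hh'}{m_um_z}\prod\psi\Big].
\end{equation}
Here $h$ and $h'$ belong to the transitions $(a_{i-1},a_i)$ and $(\bar a_{i+1},\bar a_i)$, and there are $j-i$ factors $\psi$. The first two brackets are the laws of a walk from $v$ and a walk from $o$, which we call the \emph{arms}. By Lemmas~\ref{weights}(b) and~\ref{local}, the third has a nonnegative $B$-estimator. It is taken to be zero if there is no insertion arc $u\to z$.

Thus a short procedure produces a path and a \emph{score} in $[0,B]$, such that the expected score assigned to each $\pi$ is $K(X,\pi)$.

\medskip\noindent\emph{Invalid paths.} An invalid path has at least one of the following \emph{defects}, each specified by one or two positions.
\begin{enumerate}
\item[(1)] An arc is a loop at a heavy vertex, or two arcs use the same pair of heavy vertices.
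\item[(2)] An arc uses a pair in $F$.
\item[(3)] An insertion arc joins two light vertices that are adjacent in $X$.
\item[(4)] Two positions hold the same light vertex.
\end{enumerate}
Indeed, a repeated pair with a light end leads to (4). The only case to check is two consecutive arcs $u\to z\to u$ with $u$ heavy and $z$ light. They have opposite types, so one is the dummy, and then $z=v=v_0$.

Fix $j$ and a defect. Since $j\ge20$, we can choose $i$ in~\eqref{bridge} at distance at least $3$ from the positions of the defect. Generate the arm from $v$, and then the arm from $o$. At the step that would complete the defect, do not sample. Instead force the defect to occur, and multiply the score by an estimate of the probability of the forced move, from Lemma~\ref{local}. The score is zero if the required arcs do not exist. Writing $u$ for the current vertex, the multipliers are as follows.

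In case (1) the pair is known and $u$ is heavy, so the multiplier is at most $B/m_u\le B/D$.

In case (2) choose a pair of $F$ uniformly. If it contains $u$, then $m_u\ge\sqrt D/2$. The multiplier, including a factor $|F|$, is at most $B|F|/\sqrt D$.

In case (3) choose an edge $uz$ at $u$ uniformly. If both ends are light, the multiplier, including a factor $m_u$, is at most $Bp_{uz}\le BM^{-1/2}$.

In case (4) the light vertex $z$ to be revisited is known. If it is entered by an insertion, the multiplier is at most $Bp_{uz}/m_u\le BD/M$. If it is entered by a deletion that begins the arm from $o$, the multiplier is at most $B/m_o$. It cannot be entered by a deletion that begins the arm from $v$, since then $z=v$ and $X$ has no loops. Otherwise it is entered by an insertion $u\to u'$ followed by a deletion $u'\to z$ in the same arm. We force both steps by choosing the edge $zu'$ uniformly among the edges at $z$. By Lemma~\ref{weights}(b), the multiplier is at most
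\[
m_z\cdot\frac{Bp_{uu'}}{m_u}\cdot\frac B{m_{u'}}\le\frac{BD}M.
\]

Finally divide the score by the number of defects of the resulting path, which takes at most $j$ probes to find. Summing over the $O(j^2)$ defects, with $j$ drawn from $(\beta_j)$, gives a $\theta$-estimator for the total weight of the invalid paths. Its bound on the number of probes does not involve $F$. This proves the claim for $f$.

\medskip\noindent\emph{The backward total.} By Lemma~\ref{sym},
\[
b(X')=\sum_{\pi\text{ valid}}K(X',\pi)+\sum_{\pi\text{ valid}}(\chi-1)K(X',\pi).
\]
The first sum is the forward total for $(\rr',-s,-t)$, which we have just treated. For the second, generate a scored path in $X'$. Output zero if it is invalid, and otherwise multiply its score by an estimate of $\chi-1$. This is a $(B/D)$-estimator.

\medskip\noindent\emph{Drawing a path.} Generate scored paths, and keep a valid one with probability equal to its score divided by $B$. Each trial succeeds with probability $f(X)/B\ge1/(2B)$, and the path kept has the required law.
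\end{proof}

\end{document}
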